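\documentclass{amsart}
\usepackage{amssymb}

\title[The Tate conjecture without semisimplicity]{The Tate conjecture implies the standard conjectures in characteristic $p$ up to one motive of rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\bF{\mathbf F}
\newcommand\bP{\mathbf P}
\newcommand\bQ{\mathbf Q}
\newcommand\bR{\mathbf R}
\newcommand\bZ{\mathbf Z}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\DeclareMathOperator{\End}{End}
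\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\IC}{IC}

\begin{document}

\begin{abstract}
Assume that the $\ell$-adic and crystalline Tate classes over finite fields are spanned by algebraic classes. We prove that semisimplicity of Frobenius and all the standard conjectures follow, unless one particular motive of rank three exists. This motive, if it exists, is not an integral combination of motives of smooth projective varieties.
\end{abstract}

\maketitle

\section{Introduction}
The Hodge standard conjecture for abelian varieties was proved for fourfolds by Ancona \cite{Anc}, and his method was extended by Koshikawa \cite{Ko} and Agugliaro \cite{Agu}. By a theorem of Milne \cite{Mi02}, the case of all abelian varieties follows from the recent preprint \cite{OAI}. Milne also showed that the standard conjectures hold for \emph{all} varieties over $\bF=\overline{\bF}_p$ if
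\begin{enumerate}
\item the Tate classes are spanned by algebraic classes, and
\item Frobenius acts semisimply;
\end{enumerate}
see \cite{Mi20}. In characteristic $0$, Moonen \cite{Mo} proved that the analogue of the first assumption implies that of the second. His argument uses Hodge--Tate theory and does not apply to finite fields. In this paper, we study what the first assumption gives by itself.

For a prime $v$, let $H_v$ be $v$-adic cohomology if $v\neq p$ and rational crystalline cohomology if $v=p$. Consider the following statement.
\begin{itemize}
\item[$(T_v)$] For every smooth projective $X$ over $\bF$ and every $r$, the algebraic classes span the subspace of $H^{2r}_v(X)(r)$ fixed by a power of Frobenius.
\end{itemize}
Let $\cM$ be the category of numerical motives over $\bF$ with rational coefficients.

\begin{thm}\label{main}
Assume $(T_v)$ for every prime $v$. Exactly one of the following holds.
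\begin{enumerate}
\item The category $\cM$ is generated by abelian varieties. For every smooth projective variety over $\bF$ and every $v$, Frobenius is semisimple, homological and numerical equivalence agree, and the Lefschetz and Hodge standard conjectures hold.
\item There is a simple motive $U$ of rank three, unique up to isomorphism, on whose realizations Frobenius is unipotent with a single Jordan block. The category $\cM$ is generated by abelian varieties and $U$. No odd multiple of $[U]\in K_0(\cM)$ is an integral combination of classes $[h(X)(r)]$ with $X$ smooth and projective.
\end{enumerate}
\end{thm}

So semisimplicity may be replaced in Milne's theorem by hypotheses that do not mention Frobenius.

\begin{cor}\label{criteria}
Assume $(T_v)$ for every $v$, and assume either that
\begin{itemize}
\item the classes $[h(X)(r)]$ generate $K_0(\cM)\otimes\bZ/2$, or that
\item every orthogonal motive of rank three with trivial determinant is, after extending coefficients, the adjoint motive of a motive of rank two.
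\end{itemize}
Then Frobenius is semisimple and all the standard conjectures hold over $\bF$.
\end{cor}

The second hypothesis is the first case, over $\bF$, of Serre's lifting problem for motivic Galois groups \cite{Se,Pa}. With neither hypothesis, we still obtain the following.

\begin{cor}\label{poles}
Assume $(T_v)$ for every $v$. Let $X$ be smooth and projective over $\bF_q$. After a finite extension of $\bF_q$, the order of the pole of $Z(X,t)$ at $q^{-r}$ either equals the rank of the group of codimension $r$ cycles modulo numerical equivalence, or exceeds it by at least six.
\end{cor}

We first prove a statement that needs only one prime. We call a simple motive \emph{exotic} if it is not in the subcategory generated by abelian varieties. Weil numbers are always taken up to extension of the finite field.

\begin{thm}\label{general}
Assume $(T_\ell)$ for one prime $\ell\ne p$. The simple objects of $\cM_{\overline\bQ}$ are classified by their Frobenius eigenvalue, which is an arbitrary Weil number, and their rank, which is an arbitrary element of a set $R$. The set $R$ is $\{1\}$, the set of odd positive integers, or the set of all positive integers. In the last case, $(T_v)$ fails for some prime $v$.
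\end{thm}

\begin{rem}
We fall short of proving that $(T_v)$ for all $v$ implies semisimplicity: we cannot exclude case (2) of Theorem \ref{main}. Our obstruction is a parity, and it does not see $U\oplus U$.
\end{rem}

\begin{rem}
The three cases of Theorem \ref{general} correspond to the groups $1$, $\mathrm{PGL}_2$ and $\mathrm{SL}_2$. That Jordan blocks give rise to $\mathrm{SL}_2$ modulo numerical equivalence is the categorical Jacobson--Morozov theorem of Andr\'e--Kahn and O'Sullivan \cite{AK}. The comparison of a real place with all the finite places is in the spirit of \cite{Anc}. We do not use \cite{OAI}.
\end{rem}

Section \ref{sec:ineq} proves an unconditional inequality for primitive algebraic classes. In Section \ref{sec:exotic}, it shows that the endomorphism algebra attached to a Jordan block of size two is not split at the real place, whereas $(T_v)$ splits it at $v$. In Section \ref{sec:spin}, we show that a variety with the wrong parity would produce a Jordan block of even size, by applying Lafforgue's theorem to a spin representation.

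\section{An inequality of Hodge type}\label{sec:ineq}
In this section no conjecture is assumed. Cohomology is $\ell$-adic with $\ell\neq p$, and Tate twists are omitted. We use weights and the decomposition theorem freely \cite{De80,BBD}.

\begin{thm}\label{ineq}
Let $X$ be smooth and projective of dimension $2n$ over $\bF$, with an ample class $L$. If $\alpha\in H^{2n}(X)$ is algebraic and $L\alpha=0$, then $(-1)^n\alpha^2\ge0$.
\end{thm}

From a class of the wrong sign, we will construct a family whose monodromy invariants carry a degenerate pairing. The choice of a rational parameter that forces degeneracy goes back to Bloch and Gieseker \cite{BG}. The use of high tensor powers follows Deligne's proof of the Weil conjectures. Hypersurfaces containing a given subvariety were studied in \cite{OS}. We need the following two results.
\begin{itemize}
\item[(WL)] If $\Omega\to\bP^r$ is quasi-finite, $\cK$ is perverse on $\Omega$, and $\Omega'$ is a general hyperplane section, then $H^i(\Omega,\cK)\to H^i(\Omega',\cK)$ is bijective for $i<-1$ and injective for $i=-1$ (Deligne, \cite[A.5]{Ka93}).
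\item[(M)] For the family of smooth sections of degree $d\geq3$ of a smooth connected projective variety of odd dimension $\geq3$, the geometric monodromy group of the vanishing cohomology $V$ is $\mathrm O(V)$, provided that $\dim V>8$ (\cite[2.2.4]{Ka04}; see also \cite[4.4]{De80}).
\end{itemize}

The cases $n\le1$ of Theorem \ref{ineq} are classical. Assume that $n\geq2$, that $X$ is connected, and that $L$ is very ample. Write $Q$ for $(-1)^n$ times the intersection form on a variety of dimension $2n$, and $P\subset H^{2n}(X)$ for the primitive part. \emph{Suppose that $Q(\alpha)<0$.}

Let $s,s'$ be sections of $L^d$ with zero loci $Y,Y'$, such that $Y'$ and $B=Y\cap Y'$ are smooth. They define a pencil $\widetilde X\to\bP^1$, where $\widetilde X$ is the blow-up of $X$ along $B$. Let $V\subset H^{2n-2}(B)$ be the orthogonal complement of $H^{2n-2}(X)$. The blow-up formula gives an orthogonal sum
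\[
H=P\oplus V\subset H^{2n}(\widetilde X).
\]

\begin{lem}\label{pencil}
After multiplying $\alpha$ by a nonzero integer, we can choose $d\geq 3$, $s$ and $s'$ so that
\begin{enumerate}
\item $\dim V>8$ and $\dim H^{2n}(Y)\le\dim H^{2n-2}(X)+1$;
\item there is a $\bQ$-cycle $x$ on the fiber $Y$ whose class in $\widetilde X$ is $\alpha+\beta$, with $\beta\in V$ and $0<Q(x)<Q(\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first arrange that $\alpha=[Z]-c_0L^n$ with $Z$ smooth and connected, following \cite{Kl69}. Take $\xi\in K_0(X)$ supported in codimension $n$ such that $c_n(\xi)$ is a nonzero multiple of $\alpha$. Write $\xi=[\mathcal E]-u[L^j]$ with $\mathcal E$ a vector bundle of rank $u\geq n$. Then $c_n(\mathcal E\otimes L^i)-c_n(\xi)$ is a multiple of $L^n$. For $i\gg0$, let $Z$ be the degeneracy locus of a general map $\cO^{u-n+1}\to\mathcal E\otimes L^i$. The corank two locus is empty, as $2(n+1)>2n$. Since the sections generate $1$-jets, a dimension count shows that $Z$ is smooth. Since they separate points, the variety of maps together with two distinct points of their degeneracy locus is irreducible, so $Z$ is connected.

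For $d\gg0$, take $Y$ general among the hypersurfaces containing $Z$, and then $Y'$ general. The singularities of $Y$ are finite in number and lie on $Z$, so $B$ is smooth. The dimension of $V$ tends to infinity with $d$. There is an exact sequence
\[
H_{2n}(Z)\to H_{2n}(Y)\to H^{2n-2}(Y\setminus Z),
\]
and the last term is $H^{2n-2}(X\setminus Z)=H^{2n-2}(X)$ by (WL). This proves (1).

Put $x=Z-(c_0/d)L^{n-1}\cdot Y$. Its image in $X$ is $\alpha$. Its restriction to $B$ has image $dL\alpha=0$ in $X$, so it lies in $V$. Thus $x=\alpha+\beta$ with $\beta\in V$ and $\beta^2=-(x|_B)^2$. If $N_Z$ is the normal bundle of $Z$, then
\[
(x|_B)^2=\int_Z dL\cdot c_{n-1}(N_Z-[L^d])-c_0^2L^{2n}.
\]
Hence $Q(\beta)=d^n\deg Z+O(d^{n-1})$, and $Q(x)=Q(\alpha)+Q(\beta)$ gives (2).
\end{proof}

Next, we move $B$ while keeping $X$ fixed.

\begin{lem}\label{sheaf}
There are a ruled surface $\pi\colon\Sigma\to C$ with a section $E$, a point $0\in C$, and a complex $K$ on $\Sigma$ with a perfect pairing $K\otimes K\to\bQ_\ell[2-4n]$, with the following properties.
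\begin{enumerate}
\item Over a neighborhood of $0$, $K$ is an orthogonal direct summand of $R\varphi_*\bQ_\ell$. Here $\varphi\colon\cX\to\Sigma$ is projective, $\cX$ is smooth over $C$, and the fiber of $\varphi$ at $0$ is $\widetilde X\to\bP^1$.
\item $K[2n+1]$ is pure and perverse, and has no vanishing cycles for $\pi$. We have $R\pi_*K=\cH[-2n]$, where $\cH$ is lisse with fiber $H$ at $0$. Its geometric monodromy group $G$ fixes $P$, and $\mathrm{SO}(V)\subset G\subset\mathrm O(V)$.
\item At the point $o\in\Sigma$ over $0$ corresponding to $Y$, the stalk of $K$ lies in degrees $\le2n$ and has dimension at most one in degree $2n$.
\item The cup product with $[E]$ acts on $\cH$ as $[0]\cup h$, where $h\in\End(H)$ is zero on $P$ and is a rational scalar $c$ on $V$.
\end{enumerate}
\end{lem}

\begin{proof}
For a general section $g$ of $L^d$, the sections $s_t=s+tg$ cut out a Lefschetz pencil $(B_t)$ on $Y'$, with $t\in C_0=\bP^1$ \cite[XVII]{SGA7}. Its monodromy group on $V$ is $\mathrm O(V)$ by (M). Indeed, by Bertini's theorem, a connected finite \'etale cover of the space of smooth sections stays connected on a general line through $s$, and we apply this to the Frattini quotient of the monodromy image. As $\dim B$ is even, the local monodromies are finite, and the Betti numbers of $B_t$ outside degree $2n-2$ do not depend on $t$ \cite[XV]{SGA7}.

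Let $\pi_0\colon\Sigma_0\to C_0$ parametrize the members of the pencils $\langle s_t,s'\rangle$, and let $\varphi_0\colon\cX_0\to\Sigma_0$ be the universal member. Then $\cX_0$ is the blow-up of $X\times C_0$ along the total space of $(B_t)$, so it is smooth. The map $\cX_0\to C_0$ has finitely many critical points. None lies over the section defined by $s'$.

Let $A\subset H^*(X)$ be spanned by the classes $L^jy$ with $y$ primitive of degree $i$ and $i+j\le2n-1$. The pairing $\int_XLaa'$ is perfect on $A$. So the constant complex with value $A$ is an orthogonal direct summand of $R\varphi_{0*}\bQ_\ell$. Let $K_0$ be its complement. The complement of $\cX_0$ in $X\times\Sigma_0$ is affine over $\Sigma_0$, so Artin vanishing and self-duality show that $K_0[2n+1]$ is perverse.

By the blow-up formula, every stalk of $R\pi_{0*}K_0$ is concentrated in degree $2n$. The stalk at $0$ is the orthogonal complement of $A\otimes H^*(\bP^1)$, which is $H$. In particular $K_0$ has no punctual summand, so its stalks lie in degrees $\le2n$. Since $A^{2n}=LH^{2n-2}(X)$, Lemma \ref{pencil} gives (3).

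Choose a connected finite cover $C\to C_0$, \'etale over $0$, that kills the local monodromies, and a point $0\in C$ above $0$. Define $\Sigma$ and $\cX$ by base change, and let $E$ be the section defined by $s'$. Let $\Delta\subset\Sigma$ be the finite image of the critical points. Outside $\Delta$, the pullback $K_1$ of $K_0$ is pure, self-dual, and perverse up to shift. Let $K$ be its intermediate extension across $\Delta$.

The cone of $K_1\to K$ is punctual and lies in degrees $\le2n$. So the pure self-dual complex $R\pi_*K[2n+1]$ has no cohomology sheaf in degree $\geq0$, and therefore has no punctual summand. It equals $\cH[1]$, where $\cH$ is lisse because the local monodromies are trivial. The vanishing cycles of $K$ are supported on $\Delta$ and have no cohomology, so they vanish. This proves (1) and (2).

The class $[E]$ acts by an element of $H^2(C,\mathcal{E}nd\,\cH)$. This element is $[0]\cup h$ for a unique $G$-invariant $h$, which preserves $P$ and is a scalar $c$ on $V$. Every element of $P$ restricts to zero on $\varphi^{-1}(E)=Y'\times C$, so $h$ is zero on $P$. Finally, the cup product with $[E]$ is the composite
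\[
R\pi_*K\to K|_E\to R\pi_*K[2]
\]
of maps between lisse complexes on $C$. The composite in the other order is the cup product with the Chern class of the normal bundle of $E$. Taking traces in $H^2(C,\bQ_\ell)$ gives $c\dim V=\pm E^2\cdot\operatorname{rank}(K|_E)$. So $c$ is rational.
\end{proof}

Fix an integer $e>|c|$ such that $\lambda=\cO(E+e\pi^{-1}(0))$ is very ample. Let $k$ be a positive even integer, and put $T=(H^{\otimes k})^G$. We also write $Q$ for the product form on $H^{\otimes k}$. Let $\Theta$ act as $3(ke+cj)$ on the part of $T$ with exactly $j$ tensor factors in $V$.

\begin{lem}\label{gram}
Let $m\geq1$ and $a,b>2m$ be integers. The symmetric form on $T\oplus\bigoplus_{i=1}^m\bQ_\ell x_i$ defined by
\[
\langle w,w'\rangle=(a+b)Q(\Theta w,w'),\quad \langle x_i,w\rangle=Q(x^{\otimes k},w),\quad\langle x_i,x_j\rangle=\delta_{ij}Q(x)^k
\]
is nondegenerate.
\end{lem}

\begin{proof}
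We realize this quadratic space as the monodromy invariants of a family. Put $N=nk$. Let $M$ be the $k$-th fiber power of $\Sigma$ over $C$, with projections $p_i$, and set $\cK=\bigotimes p_i^*K$ and $\eta=\bigotimes p_i^*\lambda^3$. By the K\"unneth formula for nearby cycles \cite[4.7]{Il}, $\cK$ has no vanishing cycles over $C$. Its fibers are perverse up to shift. So $\cK[2N+1]$ is the intermediate extension of its restriction over a neighborhood of $0$, and it is pure and self-dual. We have $H^i(M,\cK)=H^{i-2N}(C,\cH^{\otimes k})$. We use the same letter for the pullbacks of $\cK$, so that $H^{2N}(M\times\bP^1,\cK)=T$.

Choose distinct points $z_1,\dots,z_m\in\bP^1$. Let $S$ consist of the points $((o,\dots,o),z_i)$, and put $\Omega=(M\times\bP^1)\setminus S$. By perversity, $H^{2N}(\Omega,\cK)=T$. Let $J$ be the ideal of the first order neighborhood of $S$ in $\bigcup_iM_0\times\{z_i\}$, where $M_0$ is the fiber at $0$. Set
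\[
\Lambda=H^0\bigl(J\otimes(\eta\boxtimes\cO(a))\bigr)\times H^0\bigl(J\otimes(\eta\boxtimes\cO(b))\bigr).
\]
As $a,b>2m$, each of the two linear systems generates $J$ and defines an immersion of $\Omega$. Let $\cD\to\Lambda$ be the family of common zero loci. Its part $\cD^\circ$ over $\Omega$ is a vector bundle over $\Omega$.

A general fiber $D$ is smooth at each point of $S$, with the same tangent space as $M_0$. Hence its preimage $\cX_D$ in $\cX\times_C\dots\times_C\cX\times\bP^1$ is smooth along the fibers $Y^k$ over $S$. So $\cK|_D$ is pure and self-dual near $S$. The same holds on $D\setminus S$, by smooth pullback to $\cD^\circ$ and generic base change. Thus, over a dense open set $\Lambda'\subset\Lambda$, the complex $\cK$ is pure on $\cD_{\Lambda'}$, and the spaces $H^{2N}(D,\cK)$ form a pure lisse sheaf with a perfect pairing. Its geometric monodromy is semisimple \cite[3.4.1]{De80}, so the pairing is nondegenerate on the space $I$ of invariants.

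The cycle $x^{\times k}$ on the fiber of $\cX_D$ over the $i$-th point of $S$ defines a class $x_i\in I$. It belongs to the summand $\cK$ because $x$ annihilates $A$. By Lemma \ref{sheaf}(3) and duality, the classes of degree $2N$ supported at this point form a space of dimension at most one. There is also a restriction map $T\to I$.

These classes have the stated pairings. The first formula follows from Lemma \ref{sheaf}(4), since $D$ has class $(\eta+a[\mathrm{pt}])(\eta+b[\mathrm{pt}])$. The second is computed on $Y^k$. For the third, let $t$ be a parameter of $C$ at $0$. Near a point of $S$, the equations of $D$ have the form $t=r_1$, $z-z_i=r_2$, where $r_1,r_2$ vanish to order two. Replacing $r_1,r_2$ by $\varepsilon r_1,\varepsilon r_2$ deforms $\cX_D$ to $\widetilde X^k$ through varieties that are smooth along the fixed proper subvariety $Y^k$. So the self-intersection of $x^{\times k}$ is $Q(x)^k$. In particular, the $x_i$ form a basis of the classes supported on $S$.

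By (WL) applied twice, $T\to H^{2N}(D\setminus S,\cK)$ is injective. It remains to show that every $y\in I$ restricts to an element of its image. By the decomposition theorem, $y$ lifts to a class of the lowest weight $2N$ in $H^{2N}(\cD_{\Lambda'},\cK)$. The restriction of this class to $\cD^\circ_{\Lambda'}$ extends to $\cD^\circ$, because the obstruction lies in a local cohomology group of weights $>2N$. Finally, $H^{2N}(\cD^\circ,\cK)=H^{2N}(\Omega,\cK)=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
Let $w$ be the orthogonal projection of $x^{\otimes k}$ to $T$, and put $\nu=\dim V$. The projection of $\beta^{\otimes j}$ to the $G$-invariants is zero for odd $j$. For even $j$, it has norm $\mu_jQ(\beta)^j$, where
\[
\mu_j=\frac{1\cdot3\cdots(j-1)}{\nu(\nu+2)\cdots(\nu+j-2)}
\]
is the $j$-th moment of a coordinate on the unit sphere in $\bR^\nu$. Therefore
\[
\rho_k:=\frac{Q(\Theta^{-1}w,w)}{Q(x)^k}=\frac1{Q(x)^k}\sum_{j\text{ even}}\binom kj\frac{\mu_j\,Q(\alpha)^{k-j}Q(\beta)^j}{3(ke+cj)}
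\]
is rational. All the terms are nonnegative because $k$ is even, so
\[
\rho_k\geq\frac{\mu_k}{6ke}\left(\frac{Q(\beta)}{Q(x)}\right)^k.
\]
Now $\mu_k$ decays only polynomially in $k$, while $Q(\beta)>Q(x)>0$. So $\rho_k>4$ for some even $k$, and we can write $\rho_k=(a+b)/m$ with $a,b>2m$. Then the nonzero vector $x_1+\dots+x_m-\rho_k^{-1}\Theta^{-1}w$ is orthogonal to $T$ and to every $x_i$. This contradicts Lemma \ref{gram}.
\end{proof}

\section{Exotic motives}\label{sec:exotic}
The K\"unneth projectors over $\bF$ are algebraic \cite{KM}, and we modify the commutativity constraint of $\cM$ as usual. By \cite{Ja}, $\cM$ is semisimple, and the numerically trivial endomorphisms of a homological motive form a nilpotent ideal. So every $M\in\cM$ lifts to a homological motive for $H_v$, uniquely up to isomorphism. We write $H_v(M)$ for its realization.

Let $E_v$ be an algebraic closure of the coefficient field of $H_v$. The same statements hold with coefficients in $E_v$, if homological correspondences are taken to be the $E_v$-span of the algebraic classes. We regard a realization as a vector space with Frobenius, up to extension of the finite field. It is a direct sum of indecomposable objects $E_v(\pi)\otimes J_m$, where $\pi$ is a Weil number and $J_m$ is a unipotent Jordan block of size $m$.

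The statement $(T_v)$ implies the Lefschetz standard conjecture for $H_v$. Indeed, the inverse of a Lefschetz isomorphism is in the span of algebraic classes, so some algebraic class induces an isomorphism in the same direction; this suffices by \cite[2.9]{Kl68}.

\begin{lem}\label{simples}
Assume $(T_v)$. The simple objects of $\cM_{\overline\bQ}$ correspond bijectively, by realization, to the objects $E_v(\pi)\otimes J_m$ with $\pi$ a Weil number and $m\in R$. Here $R$ is the set of ranks of simple objects, and it is one of the three sets in Theorem \ref{general}. The simple objects of rank one lie in the category generated by abelian varieties.
\end{lem}

\begin{proof}
By $(T_v)$, the realization is fully faithful on homological motives with coefficients in $E_v$. So the simple numerical motives correspond to the indecomposable direct summands of realizations. Extending coefficients from $\overline\bQ$ to $E_v$ does not change the set of simple objects.

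Every $E_v(\pi)$ comes from abelian varieties, as in \cite[2.6]{Mi94}. Indeed, after a Tate twist, $\pi$ is a Weil $q$-integer of weight $i>0$. Then $\pi^{1/i}$ is a Frobenius eigenvalue of an abelian variety by Honda--Tate theory, and Frobenius is semisimple for abelian varieties. Hence $E_v(\pi)\otimes J_m$ occurs if and only if $J_m$ does. Finally,
\[
J_m\otimes J_{m'}=J_{m+m'-1}\oplus J_{m+m'-3}\oplus\dots\oplus J_{|m-m'|+1}.
\]
If $R\neq\{1\}$, it therefore contains $3$, and so all odd numbers. If it contains an even number $m$, then it contains $2$, as $J_2$ is a summand of $J_m\otimes J_{m-1}$. It then contains all positive integers.
\end{proof}

For $m\in R$, the simple object with eigenvalue $1$ and rank $m$ is isomorphic to its Galois conjugates. So there is a unique simple $U_m\in\cM$ that becomes a multiple of it over $\overline\bQ$, and $D_m=\End(U_m)$ is a central division algebra over $\bQ$.

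\begin{lem}\label{split}
If $(T_v)$ holds, then $D_m$ is split at $v$.
\end{lem}

\begin{proof}
Let $v\ne p$, and write $H_v(U_m)=J_m^{\oplus a}$. By $(T_v)$, the $\bQ_v$-span of the algebraic endomorphisms is the centralizer $\mathrm M_a(\bQ_v[t]/t^m)$ of Frobenius. The semisimple algebra $D_m\otimes\bQ_v$ is its quotient by a nilpotent ideal, so it is $\mathrm M_a(\bQ_v)$.

For $v=p$, the same argument applies once we have a $\bQ_p$-structure on $H_p(U_m)$ preserved by all algebraic endomorphisms. Choose a model over $\bF_{p^r}$, with semilinear Frobenius $\phi$. The linear Frobenius $F=\phi^r$ is unipotent, so $\phi'=\phi\exp(-r^{-1}\log F)$ has $r$-th power $1$ on this model. By Galois descent, its fixed vectors form a $\bQ_p$-structure. Algebraic endomorphisms over $\bF$ commute with $\phi$ and with $\log F$, so they preserve it.
\end{proof}

\begin{prop}\label{definite}
Assume $(T_\ell)$ for some $\ell\neq p$. If $2\in R$, then $D_2$ is not split over $\bR$.
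\end{prop}

\begin{proof}
Otherwise there is a motive $M\in\cM_{\bR}$ of rank two corresponding to $J_2$. Since $\Sym^2J_2=J_3$, every symmetric bilinear form on $M$ is zero.

By the Lefschetz standard conjecture, the primitive decomposition is motivic, and $h^i(X)$ is a summand of $h^i$ of an $i$-dimensional linear section when $i\le\dim X$. So $M(-n)$ is a summand of the primitive part $P$ of $h^{2n}(X)$, for some $X$ of dimension $2n$. Let $f\mapsto f^t$ denote the adjoint for the intersection form on $P$. An algebraic endomorphism $f$ of $P$ is a primitive class of codimension $2n$ on $X\times X$, with self-intersection $\Tr(f^tf)$. This is nonnegative by Theorem \ref{ineq}. The form $\Tr(f^tg)$ is nondegenerate on $\End_{\cM}(P)$, so it is positive definite on $\End_{\cM}(P)\otimes\bR$.

Let $f$ be a projector onto $M(-n)$. The intersection form is symmetric, so it vanishes on $M(-n)$. Then $f^tf=0$, a contradiction.
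\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The classification is Lemma \ref{simples}. If $2\in R$, then $D_2$ is not split at some finite prime $v$, by Proposition \ref{definite} and the reciprocity law for the Brauer group of $\bQ$. By Lemma \ref{split}, $(T_v)$ fails.
\end{proof}

\section{Lafforgue's theorem for spin sheaves}\label{sec:spin}
Assume $(T_v)$ for every $v$, and use $\overline\bQ_\ell$-coefficients for some $\ell\neq p$. We enlarge the finite field of definition whenever necessary. Call a vector space with Frobenius \emph{odd} if all its Jordan blocks have odd size. By Theorem \ref{general}, the cohomology of every smooth projective variety is odd. For an odd space $W$, set
\[
\omega(W)=\#\{\text{Jordan blocks of size}\equiv\pm3\bmod8\}\in\bZ/2.
\]

\begin{prop}\label{parity}
For every smooth projective $X$ and every $r$, we have $\omega(H^{2r}(X))=0$.
\end{prop}

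We use the following consequence of Lafforgue's construction of the Langlands correspondence \cite[VI.27, VII.6]{Laf}. Let $\cS$ be a geometrically irreducible lisse sheaf with determinant of finite order on a smooth curve over a finite field. Then $\cS$ is pure of weight $0$, and over $\bF$ it is generically a subquotient of $R^if_!\overline\bQ_\ell$ for a morphism $f$ of varieties. The passage to simply connected monodromy groups below is modelled on \cite{Dr}.

\begin{lem}\label{stalk}
Let $\cS$ be as above, on a dense open subset of a smooth projective curve $C$, with connected arithmetic monodromy group. For $s\in C$, let $\cS_s^0$ be the weight $0$ quotient of the inertia invariants at $s$. Then $\cS^0_s$ is odd.
\end{lem}

\begin{proof}
The monodromy group is connected and reductive. By Chebotarev's theorem, there is a point $s'\ne s$ at which $\cS$ is lisse and Frobenius is semisimple. Let $\rho\colon\Sigma\to C\times\bP^1$ be the blow-up of $(s,0)$ and $(s',0)$, and let $\IC$ be the intermediate extension to $\Sigma$ of the pullback of $\cS[2]$.

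The sheaf $\mathcal H^{-1}(\IC)$ is punctual, so $R\rho_*\IC$ is perverse. It is pure, so it decomposes by supports compatibly with Frobenius. Its summand at $(s,0)$ is $H^0(E,\IC)$, where $E$ is the exceptional curve. This space is pure of weight $2$, and it is the cokernel of
\[
H^0(E,\mathcal H^{-1}(\IC))\to H^2(E,\mathcal H^{-2}(\IC))=\cS^{I_s}(-1).
\]
The source has weights $\le1$, so the cokernel is $\cS^0_s(-1)$. The same applies at $s'$. Hence $\cS_s^0(-1)$ and $\cS_{s'}(-1)$ are direct summands of $H^0(\Sigma,\IC)$.

By Lafforgue's theorem, de Jong's alterations \cite{dJ}, and induction on dimension, there is a morphism $g\colon W\to\Sigma$, with $W$ smooth and projective, such that $\IC$ is a geometric constituent of $Rg_*\overline\bQ_\ell$. By relative hard Lefschetz \cite[5.4.10]{BBD} and \cite{De68}, this complex is the sum of its shifted perverse cohomology sheaves already over a finite field. Their geometric isotypic components are stable under Frobenius. So $H^0(\Sigma,\IC)\otimes M$ is a Frobenius-equivariant direct summand of $H^*(W)$, for some nonzero space $M$ with Frobenius.

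Thus $\cS_{s'}\otimes M$ and $\cS_s^0\otimes M$ are odd. The first shows that $M$ is odd. The second then shows that $\cS_s^0$ is odd, since the tensor product of an even block and an odd block has only even blocks.
\end{proof}

\begin{lem}\label{spin}
Let $\cW$ be a geometrically irreducible orthogonal lisse sheaf on a dense open subset of $C$. Suppose that the inertia at $s$ is unipotent, with logarithm $N$ of even rank $2g$ and $N^2=0$. If the nearby fiber $W$ at $s$ is odd, then $\omega(W)=0$.
\end{lem}

\begin{proof}
Since $\cW$ is geometrically irreducible and orthogonal, its arithmetic and geometric monodromy groups have the same identity component, which is semisimple \cite[1.3]{De80}. After a finite cover of $C$, we may assume that the monodromy lifts to $\mathrm{Spin}(W)$, with connected Zariski closure and unipotent inertia. The spin representation then defines a lisse sheaf $\cS$. It is a direct sum of sheaves as in Lemma \ref{stalk}, so $\cS^0_s$ is odd.

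By the weight-monodromy theorem \cite[1.8.4]{De80}, $\cS_s^0$ is the primitive part of weight $0$ of the nearby fiber of $\cS$, and so is a Frobenius-stable direct summand of it. The weight $i$ occurs in this fiber with multiplicity proportional to $\binom{2g}{g+i}$. Since $\binom{2g}{g}>\binom{2g}{g+2}$, we have $\cS^0_s\neq0$.

Extend the unipotent part of Frobenius to a homomorphism $\mathrm{SL}_2\to\mathrm{Spin}(W)$. A block of size $2j+1$ in $W$ contributes the positive $\mathrm{SL}_2$-weights $2,4,\dots,2j$. Half of their sum is $j(j+1)/2$, which is odd exactly when $2j+1\equiv\pm3\bmod8$. So every $\mathrm{SL}_2$-weight of the spin representation is congruent to $\omega(W)$ modulo $2$. If $\omega(W)=1$, all Jordan blocks of the nearby fiber of $\cS$ have even size. This contradicts the existence of the nonzero odd summand $\cS_s^0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{parity}]
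We may assume that $X$ is connected. We argue by induction on $r$, the case $r=0$ being clear. If $\dim X<2r$, use hard Lefschetz. If $\dim X>2r$, cut $X$ down to dimension $2r+1$ and take a section $X'$ of high degree. Then $H^{2r}(X')=H^{2r}(X)\oplus V$. By (M) and Chebotarev's theorem, we can choose $X'$ so that Frobenius is semisimple on $V$. So we may assume that $\dim X=2r$.

Take a Lefschetz pencil of high degree on $X$, with base locus $B$, parameter $u$, and smooth fiber at $u=\infty$. Let $\cV$ be the middle extension to $\bP^1$ of its vanishing cohomology. It is nonzero, tame, symplectic, and geometrically irreducible. The space $H=H^1(\bP^1,\cV)$ is the direct sum of the primitive part of $H^{2r}(X)$ and a Tate twist of the vanishing part of $H^{2r-2}(B)$ \cite[XVIII]{SGA7}. By induction, $\omega(H)=\omega(H^{2r}(X))$.

Consider the double covers $\cC_b$ of $\bP^1$ given by $y^2-y=bu$. Let $\cW_b$ be the anti-invariant part of $H^1(\cC_b,\cV)$. On a dense open subset of the $b$-line, these spaces form a lisse sheaf $\cW$, and $\cW(r)$ is orthogonal. For odd $p$, it is the middle convolution of $\cV$ with the quadratic character, up to a change of coordinate and a twist. For $p=2$, it is the Fourier transform of $\cV$. In both cases it is geometrically irreducible \cite[3.3.3]{Ka96}, \cite[1.3.2]{Lau}.

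In $\bP^1\times\bP^1$, the curves $\cC_b$ degenerate at $b=0$ to two copies of the $u$-line, joined by a line over $u=\infty$. The only vanishing cycles are at the two nodes, which the involution exchanges. Taking anti-invariants gives exact sequences for the nearby fiber $W$:
\[
0\to H^1_c(\mathbf A^1,\cV)\to W\to\cV_\infty(-1)\to0,\qquad 0\to\cV_\infty\to H^1_c(\mathbf A^1,\cV)\to H\to0.
\]
The inertia is unipotent with $N^2=0$. By \cite[1.8.4]{De80}, the rank of $N$ is the even number $\dim\cV_\infty$. The three pieces have distinct weights, so
\[
W\cong\cV_\infty\oplus H\oplus\cV_\infty(-1)
\]
as a space with Frobenius. Each piece is odd, and Lemma \ref{spin} gives $\omega(H)=\omega(W)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{general}, $R$ is $\{1\}$ or the set of odd positive integers.

Suppose that $R=\{1\}$. By Lemma \ref{simples}, $\cM$ is generated by abelian varieties and Frobenius is semisimple for every $v$. By $(T_v)$, the span of the algebraic endomorphisms of any motive is then a semisimple algebra. It has no nonzero nilpotent ideal, so homological and numerical equivalence agree. We have seen that the Lefschetz standard conjecture holds. Hence the form $(-1)^n\alpha\cdot\alpha'\cdot L^{\dim X-2n}$ is nondegenerate on primitive algebraic classes of codimension $n$, and does not depend on $v$. Theorem \ref{ineq}, applied to a linear section of dimension $2n$, shows that it is positive definite. This is case (1).

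Suppose that $R$ is the set of odd positive integers. By Lemma \ref{split} and reciprocity, $D_3=\bQ$. So $U=U_3$ has rank three. Its uniqueness, its realizations, and the generation statement follow from Lemma \ref{simples}, since every odd block is a summand of a tensor power of $J_3$.

For $M\in\cM$, let $\omega_0(M)$ be the value of $\omega$ on the part of $H_\ell(M)$ where the Frobenius eigenvalues are integral powers of $q$, for sufficiently divisible $q$. This defines a homomorphism $K_0(\cM)\to\bZ/2$, invariant under Tate twists, with $\omega_0(U)=1$. The space $H^{2r}(X)(r)$ is self-dual, so its Jordan blocks with eigenvalue other than $1$ come in pairs. By Proposition \ref{parity}, $\omega_0(h^{2r}(X))=0$. The odd degrees do not contribute to $\omega_0$, so $\omega_0(h(X))=0$. This is case (2).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{criteria} and \ref{poles}]
In case (2), the first hypothesis of Corollary \ref{criteria} contradicts the existence of $\omega_0$. The motive $U$ is orthogonal with trivial determinant, because $J_3$ is. Every motive of rank two over $\overline\bQ$ is a sum of motives of rank one, so its adjoint motive is not $U$. Thus the second hypothesis also excludes case (2).

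For sufficiently divisible $q$, the order of the pole in Corollary \ref{poles} is the total size of the unipotent blocks in $H^{2r}(X)(r)$. By Lemma \ref{simples}, the numerical rank is the number of such blocks of size one. The other blocks have odd size at least three, and $\omega_0(h^{2r}(X))=0$ excludes a single block of size three or five.
\end{proof}

\begin{rem}
Under $(T_v)$ for every $v$, Frobenius is semisimple on every two-dimensional Frobenius-equivariant direct summand of cohomology, in both cases of Theorem \ref{main}. This is the hypothesis under which Coleman and Edixhoven \cite{CE} prove that the Hecke polynomial at a good prime of a cuspidal eigenform of weight at least two has distinct roots.
\end{rem}

\end{document}
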